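\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ev}{ev}

\title{Interpolation for Segre--Veronese varieties and Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nine general points of $\PP^3$ lie on a smooth quadric surface. We extend this to every product of projective spaces, embedded by any very ample complete linear system: all Segre--Veronese varieties satisfy interpolation. Such a variety of dimension $n$ in $\PP^N$ can be moved through exactly $N+n+2$ general points, apart from an explicit list of Segre varieties which pass through one or two more. We also show that every Grassmannian passes through $N+n+2$ general points of its Pl\"ucker space, and that outside 56 cases this is optimal for $\Gr(a,a+b)$ with $3\le a\le b$.
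\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two points of the plane determine a line, five determine a conic, and $N+3$ general points of $\PP^N$ determine a rational normal curve. In each case the number of points is the one predicted by counting parameters. The interpolation problem asks for which families of projective varieties this prediction is correct. It can fail: the count allows a canonical curve of genus $4$ through twelve general points of $\PP^3$, but such a curve lies on a quadric.

For curves there is a detailed answer. Stevens studied canonical curves \cite{Ste89}, Atanasov, Larson and Yang treated nonspecial curves \cite{ALY19}, and Larson and Vogt settled the problem for Brill--Noether curves \cite{LV23}.

In higher dimension the literature covers a short list of families. Coble handled the Veronese surface \cite{Cob22}. After work of Eisenbud--Popescu \cite{EP00} and Coskun \cite{Cos06} on scrolls, Landesman proved interpolation for smooth varieties of minimal degree \cite{Lan18}. Landesman and Patel proved weak interpolation for del Pezzo surfaces and raised the question for Veronese varieties \cite{LP19}. Shang answered it for quadratic Veronese varieties of odd dimension \cite{Sha24}, and Deopurkar and Patel counted the cubic Veronese surfaces through $13$ points \cite{DP24}.

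For products of two or more projective spaces, the only cases we know of in the literature are the scrolls $(\PP^1\times\PP^k,\mathcal O(d,1))$ and, in the weak form, the del Pezzo surface $(\PP^1\times\PP^1,\mathcal O(2,2))$.

\subsection{Main results}

A \emph{translate} of $X\subset\PP^N$ is its image under a projective transformation. Let $m(X)$ be the largest $m$ such that $m$ general points of $\PP^N$ lie on a translate of $X$. Interpolation, recalled in Definition \ref{def:interp}, requires that $m(X)$ be as large as the parameter count allows, and that the remaining parameters can be used to meet a general linear space.

\begin{theorem}\label{thm:SV}
Let $X=\PP^{n_1}\times\dots\times\PP^{n_r}$ be embedded in $\PP^N$ by $|\mathcal O(d_1,\dots,d_r)|$, where all $n_i,d_i\geq1$ and $n=\sum n_i<N$. Then $X$ satisfies interpolation. In particular,
\[
m(X)=N+n+2+\Big\lfloor \frac{2\sum_{i<j}n_in_j}{N-n}\Big\rfloor .
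\]
The last term vanishes except in the following cases, in which all $d_i=1$.
\begin{enumerate}
\item It equals $2$ if $r=2$.
\item It equals $1$ if $r=3$ and $\frac1{n_1}+\frac1{n_2}+\frac1{n_3}\ge1$.
\item It equals $1$ if $r=4$ and the $n_i$ are $(1,1,1,1)$ or $(1,1,1,2)$ up to order.
\end{enumerate}
\end{theorem}

A \emph{minuscule variety} is the closed orbit in the projectivization of a representation of a simple group whose weights form one Weyl orbit and have multiplicity one. Grassmannians in their Pl\"ucker embeddings and spinor varieties are examples.

\begin{theorem}\label{thm:Gr}
Let $X\subsetneq\PP^N$ be a Segre product of one or more minuscule or Veronese varieties, of dimension $n$. Then $m(X)\ge N+n+2$.

For $X=\Gr(a,a+b)$ with $3\le a\le b$, equality holds and $X$ satisfies weak interpolation, except possibly in the $56$ cases
\[
a=3,\ b\le 42;\qquad a=4,\ b\le13;\qquad a=5,\ b\le 8;\qquad a=6,\ b\le7 .
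\]
\end{theorem}

For arbitrary flag varieties of large codimension we find $m(X)$ up to an error of two.

\begin{theorem}\label{thm:GP}
Let $X\subset\PP^N$ be a rational homogeneous variety of dimension $n\geq 1$, embedded by a complete linear system with $N+1\ge(n+1)^3$. Then $N+n\le m(X)\le N+n+2$.
\end{theorem}

As in \cite{ALY19,LP19,Sha24}, we reduce interpolation to the statement that certain points impose independent conditions on normal vector fields. We choose $N+1$ of the points to be a basis, and attach $n+1$ further points in a way that is preserved by Segre products. This accounts for $N+n+2$ points. For Segre varieties the remaining conditions become an explicit linear system on the cliques of a multipartite graph, and we show that this system has maximal rank.

Two ingredients are borrowed from elsewhere. Torus-fixed points, whose tangent spaces are coordinate subspaces, are a standard tool for secant varieties \cite{CGG05,BDdG07}. The principal lattice of a simplex comes from Lagrange interpolation; see \cite{CY77}.

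\subsection{Outline and notation}

Section \ref{sec:general} recalls interpolation and its infinitesimal criterion. Section \ref{sec:plan} defines anchored bases and states our strategy, and Section \ref{sec:anchors} constructs them. We prove Theorem \ref{thm:SV} for Segre varieties in Section \ref{sec:segre} and in general in Section \ref{sec:mixed}. Section \ref{sec:flag} completes the proofs of Theorems \ref{thm:Gr} and \ref{thm:GP}, and Section \ref{sec:end} lists what remains open.

We work over $\CC$. Throughout, $X\subset\PP V=\PP^N$ is smooth, irreducible and nondegenerate of dimension $n$, and
\[
v=N+1,\qquad t=n+1,\qquad c=N-n=v-t .
\]
A \emph{point of $X$} is a nonzero vector $x$ in the cone over $X$, and $T_x\subset V$ is the $t$-dimensional tangent space of the cone at $x$. We write
\[
\fa=\{A\in\End V: Ax\in T_x\text{ for all points }x\text{ of }X\}
\]
for the Lie algebra of the stabilizer of $X$ in $\GL(V)$, and put $\delta=t^2-\dim\fa$. In statements about interpolation we assume $c>0$.

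\section{Interpolation via tangent spaces}\label{sec:general}

The family $H_X$ of translates of $X$ has dimension
\[
v^2-\dim\fa=(v+t)c+\delta .
\]
Each point imposes $c$ conditions, so
\begin{equation}\label{eq:upper}
m(X)\le v+t+\lfloor\delta/c\rfloor .
\end{equation}

\begin{definition}[\cite{LP19}]\label{def:interp}
Write $\dim H_X=kc+\rho$ with $0\le\rho<c$. We say $X$ satisfies \emph{weak interpolation} if $m(X)=k$. It satisfies \emph{interpolation} if, given $k$ general points and a general linear space of dimension $c-\rho$ in $\PP^N$, some translate of $X$ contains the points and meets the linear space.
\end{definition}

\begin{remark}
In \cite{LP19} the definition refers to a component of the Hilbert scheme. For a linearly normal rational homogeneous variety the two versions agree. Indeed $H^1(\mathcal O_X)=H^1(T_X)=0$ by Bott's theorem \cite{Bot57}, so every section of the normal bundle comes from $\End V$, and $H_X$ is open in the Hilbert scheme.
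\end{remark}

For a finite collection $Z$ of points of $X$, consider
\[
\ev_Z:\End V/\fa\longrightarrow\bigoplus_{x\in Z}V/T_x,\qquad A\longmapsto (Ax)_x .
\]
The following is a form of the normal bundle criterion \cite[Theorem A.7]{LP19}.

\begin{lemma}\label{lem:criterion}
If $\ev_Z$ is surjective, then $m(X)\ge|Z|$. If moreover $\ev_{Z\cup\{z\}}$ is injective for some point $z$, then $X$ satisfies interpolation.
\end{lemma}

\begin{proof}
Let $k=|Z|$. The differential of the action map $\GL(V)\times X^k\to(\PP V)^k$ at $(1,Z)$ has the same cokernel as $\ev_Z$. This gives the first claim.

For the second, let $K=\ker\ev_Z$ and $\rho=\dim K$. Then $\dim H_X=kc+\rho$, and $K$ injects into $V/T_z$, so $\rho\le c$. If $\rho=c$, apply the first claim to $Z\cup\{z\}$. Otherwise choose a subspace $\Lambda\ni z$ of dimension $c-\rho+1$ with $Kz+T_z+\Lambda=V$. Let $I$ be the smooth variety of pairs $(x,\Lambda')$ with $x\in X\cap\PP\Lambda'$ and $\dim\Lambda'=\dim\Lambda$. The differential of the action map
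\[
\GL(V)\times X^k\times I\longrightarrow(\PP V)^k\times\Gr(\dim\Lambda,V)
\]
at $(1,Z,(z,\Lambda))$ has the same cokernel as
$\End V\to\bigoplus_{x\in Z}V/T_x\oplus V/(T_z+\Lambda)$.
This cokernel is zero, so the action map is dominant.
\end{proof}

\section{The plan for products}\label{sec:plan}

Let $\Gamma$ be a basis of $V$ consisting of points of $X$, and let $(\ell_x)_{x\in\Gamma}$ be the dual basis. The space
\[
\cA_\Gamma=\{A\in\End V: Ax\in T_x\text{ for all }x\in\Gamma\}=\bigoplus_{x\in\Gamma}\ell_x\otimes T_x
\]
has dimension $tv$.

\begin{definition}
An \emph{anchored basis} of $X$ is such a basis $\Gamma$ together with points $Y=(y_0,\dots,y_n)$ of $X$, called \emph{anchors}, for which
\[
\cA_\Gamma\longrightarrow V^{t},\qquad A\longmapsto(Ay_0,\dots,Ay_n)
\]
is bijective. In this case we put $\cK=\{A\in\cA_\Gamma: Ay_j\in T_{y_j}\text{ for all }j\}$.
\end{definition}

This is an open condition on $(\Gamma,Y)$. Note that $\cK$ contains $\fa$ and has dimension $t^2$, so $\dim\cK/\fa=\delta$.

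\begin{proposition}\label{prop:goal}
If $X$ has an anchored basis, then $m(X)\ge v+t$. If in addition one of the following holds for some points $z,z'$ of $X$, then $X$ satisfies interpolation.
\begin{enumerate}
\item The map $\cK/\fa\to V/T_z$ is injective.
\item This map is surjective, and $\cK/\fa\to V/T_z\oplus V/T_{z'}$ is injective.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $\ev_{\Gamma\cup Y}$ is surjective with kernel $\cK/\fa$. Apply Lemma \ref{lem:criterion} to $Z=\Gamma\cup Y$ or to $Z=\Gamma\cup Y\cup\{z\}$.
\end{proof}

Our strategy is to construct anchored bases one factor at a time, and then to move the anchors until (1) or (2) holds. We will use the dual form of the definition, which is a condition on the Gale transform of $\Gamma\cup Y$ (compare \cite{EP00}).

\begin{lemma}\label{lem:dual}
For vectors $w_0,\dots,w_n\in V$, the map $\cA_\Gamma\to V^t$, $A\mapsto(Aw_j)_j$, is bijective if and only if the only $\phi_0,\dots,\phi_n\in V^*$ satisfying
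\[
\sum_j\ell_x(w_j)\,\phi_j\in T_x^{\perp}\qquad\text{for all }x\in\Gamma
\]
are $\phi_0=\dots=\phi_n=0$.
\end{lemma}

\begin{proof}
The displayed condition says that $(\phi_j)_j$ annihilates the image of each $\ell_x\otimes T_x$. The source and target have the same dimension.
\end{proof}

\section{Constructing anchored bases}\label{sec:anchors}

\begin{proposition}\label{prop:minuscule}
Every minuscule variety has an anchored basis.
\end{proposition}

\begin{proof}
Let $\Gamma=\{x_\mu\}$ be a basis of weight vectors. All weights are extremal, so each $x_\mu$ is a point of $X$. Call $\mu$ and $\nu$ adjacent if $\mu-\nu$ is a root. The space $T_{x_\mu}$ is spanned by $x_\mu$ and the $x_\nu$ with $\nu$ adjacent to $\mu$, so each weight is adjacent to $n$ others.

Adjacency is symmetric. Hence $\cA_\Gamma$ consists of the matrices whose row $\mu$, for each $\mu$, lies in the $t$-dimensional space of linear forms supported on $\mu$ and its neighbors. As $X$ is irreducible and nondegenerate, $t$ general points of $X$ impose independent conditions on each of these $v$ spaces. These points are anchors.
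\end{proof}

Now let $V=S^dE$, where $E$ has basis $e_0,\dots,e_n$ and coordinates $x_0,\dots,x_n$, and let $X$ be the Veronese variety of powers $x^d$. We view $V^*$ as the space of forms of degree $d$ on $E$. A form lies in $T_{x^d}^\perp$ exactly when its partial derivatives vanish at $x$.

Write $|x|=\sum x_j$, and let $\Delta\subset E$ be the principal lattice, consisting of the nonnegative integer vectors $a$ with $|a|=d$. The form
\begin{equation}\label{eq:lagrange}
L_a=\prod_{j=0}^n\ \prod_{k=0}^{a_j-1}\Big(x_j-\frac{k}{d}|x|\Big)
\end{equation}
vanishes at all points of $\Delta$ except $a$. So $\{a^d:a\in\Delta\}$ is a basis of $V$, and the $L_a$ form the dual basis up to scalars.

\begin{proposition}\label{prop:veronese}
Every Veronese variety has an anchored basis.
\end{proposition}

\begin{proof}
Take $\Gamma=\{a^d:a\in\Delta\}$. Fix $\eta\in E$ with $|\eta|=0$ and all $\eta_j\ne0$, and put
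\[
\lambda_a=d!\prod_j\frac{\eta_j^{a_j}}{a_j!}\neq0,\qquad
F=\sum_{a\in\Delta}\lambda_a\,a^{d+1}\in S^{d+1}E .
\]
Let $\iota_j:S^{d+1}E\to S^dE$ be the linear map with $\iota_j(x^{d+1})=x_jx^d$, and let $w_j=\iota_jF=\sum_a\lambda_aa_j\,a^d$.

We first check the condition of Lemma \ref{lem:dual} for the $w_j$. Suppose $\phi_0,\dots,\phi_n$ satisfy the relations there. Then each form $G_k=\sum_jx_j\,\partial_k\phi_j$ vanishes on $\Delta$. It has degree $d$, so $G_k=0$. Put $H=\sum_jx_j\phi_j$. Euler's identity gives $d\cdot H=\sum_kx_kG_k=0$, and therefore $\phi_k=\partial_kH-G_k=0$.

Next we show that $F$ is a limit of sums of $t$ powers. Let $Q=\sum\eta_je_j^2$. As formal power series in the $e_j$,
\[
\sum_a\lambda_a\exp(a)=\Big(\sum_j\eta_j\exp(e_j)\Big)^d=\big(\eta+\tfrac12Q+\cdots\big)^d .
\]
Comparing terms of degree $d+1$ shows that $F$ is a nonzero multiple of $\eta^{d-1}Q$. Put $u_0=e_0-\eta/\eta_0$ and $u_j=e_j$ for $j\ge1$. Then $\sum\eta_ju_j=0$ and $\sum\eta_ju_j^2=Q+\eta\, l$ for some $l\in E$. Choose $g_j\in E$ with $\sum\eta_jg_j=-\frac d2\,l$. Then
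\[
\sum_j\eta_j\,(\eta+\epsilon u_j+\epsilon^2g_j)^{d+1}=\epsilon^2\binom{d+1}{2}\eta^{d-1}Q+O(\epsilon^3),
\]
as required.

By openness, there is $F'=\sum_{j=0}^nf_j^{\,d+1}$ such that no nonzero element of $\cA_\Gamma$ kills all the $\iota_jF'$. These vectors lie in the span of $f_0^d,\dots,f_n^d$, so the $f_j^d$ are anchors.
\end{proof}

\begin{proposition}\label{prop:product}
Let $(\Gamma',Y')$ and $(\Gamma'',Y'')$ be anchored bases of $X'$ and $X''$, such that $y'_0$ and $y''_0$ have no zero coordinate. Then the basis $\Gamma'\otimes\Gamma''$, with the anchors
\[
y'_0\otimes y''_0,\qquad y'_j\otimes y''_0\ \ (j\ge1),\qquad y'_0\otimes y''_k\ \ (k\ge1),
\]
is an anchored basis of the Segre product $X'\times X''$.
\end{proposition}

\begin{proof}
Rescale the bases so that all coordinates of $y'_0$ and $y''_0$ equal $1$. We use Lemma \ref{lem:dual}. Suppose that for all $x'\in\Gamma'$ and $x''\in\Gamma''$ the form
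\[
\phi_0+\sum_{j\ge1}\ell_{x'}(y'_j)\,\phi'_j+\sum_{k\ge1}\ell_{x''}(y''_k)\,\phi''_k
\]
vanishes on $T_{x'\otimes x''}$, which contains $T_{x'}\otimes x''$. Fix $x''$ and restrict all forms to $V'\otimes x''$. The restrictions of $\phi_0+\sum_k\ell_{x''}(y''_k)\phi''_k$ and of the $\phi'_j$ satisfy the relations of Lemma \ref{lem:dual} for $X'$, so they vanish. Since $x''$ runs through a basis, all $\phi'_j=0$. By symmetry all $\phi''_k=0$, and then $\phi_0=0$.
\end{proof}

By openness, the hypothesis on $y'_0$ and $y''_0$ can always be arranged, and it is inherited by $y'_0\otimes y''_0$. Together with Proposition \ref{prop:goal}, the three propositions prove the first assertion of Theorem \ref{thm:Gr}.

For a Segre--Veronese variety, $\fa$ is the image of $\bigoplus_i\mathfrak{gl}_{n_i+1}$ and has dimension $1+\sum n_i(n_i+2)$. Writing $\sigma_k$ for the $k$-th elementary symmetric polynomial in $n_1,\dots,n_r$, we find
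\[
\delta=2\sigma_2 .
\]
If $r=1$ then $\delta=0$, and Theorem \ref{thm:SV} follows from Proposition \ref{prop:goal}(1). In the next two sections we assume $r\ge2$.

\section{Segre varieties and cliques}\label{sec:segre}

In this section all $d_i=1$ and $V=E_1\otimes\dots\otimes E_r$.

\subsection{An explicit linear system}

Let $P_1,\dots,P_r$ be disjoint sets with $|P_i|=n_i$, and let $G=K_{n_1,\dots,n_r}$ be the complete multipartite graph with these parts. Give $E_i$ a basis consisting of a vector $o_i$ and vectors $e_p$ for $p\in P_i$.

The product basis $\Gamma$ of $V$ is indexed by the cliques $J$ of $G$, including the empty one. The vector indexed by $J$ has the factors $e_p$ for $p\in J$, and $o_i$ elsewhere. Let $U_J$ be the set of $t$ cliques whose basis vectors differ from that of $J$ in at most one factor. As in Proposition \ref{prop:minuscule}, $\cA_\Gamma$ consists of the matrices whose row $J$ is supported on $U_J$.

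Choose general numbers $M_{pq}$, one for each ordered pair of adjacent vertices, and set $M_{pp}=1$. Choose general numbers $h_p$, one for each vertex. We define points $y_0$, $y_p$ and $z$ of $X$ by their coordinates:
\[
(y_0)_J=1,\qquad
(y_p)_J=\begin{cases}\prod_{q\in J\setminus p}(1-M_{qp})^{-1}&p\in J,\\ 0&p\notin J,\end{cases}
\qquad z_J=\prod_{q\in J}(1-h_q)^{-1}.
\]
For each clique $J$, let $(\gamma^J_p)_{p\in J}$ be the unique solution of
\begin{equation}\label{eq:gamma}
\sum_{p\in J}M_{qp}\,\gamma^J_p=h_q\qquad(q\in J).
\end{equation}

\begin{lemma}\label{lem:model}
The points $y_0$ and $y_p$ are anchors for $\Gamma$. For every family $u=(u_{pq})$ indexed by ordered pairs of adjacent vertices, there is $A_u\in\cK$, linear in $u$, with $(A_uz)_J=z_J\,\Phi_J(u)$, where
\[
\Phi_J(u)=\sum_{\substack{p,q\in J\\ p\ne q}}\gamma^J_p\,u_{pq}.
\]
\end{lemma}

\begin{proof}
Fix $J$ and restrict all vectors to the coordinates in $U_J$. This set consists of $J$, the cliques $J\setminus q$ for $q\in J$, and, for each $p\notin J$, one clique containing $p$. For $p\notin J$, the restriction of $y_p$ is nonzero and supported on that last clique.

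Modulo these restrictions, only the coordinates $J$ and $J\setminus q$ remain. There the vectors $y_0$, $y_p/(y_p)_J$ for $p\in J$, and $z/z_J$ become
\[
\big(1;(1)_q\big),\qquad\big(1;(1-M_{qp})_q\big),\qquad\big(1;(1-h_q)_q\big).
\]
The matrix $(M_{qp})_{q,p\in J}$ is invertible, so $y_0$ and all the $y_p$ restrict to a basis of $\CC^{U_J}$. This holds for every $J$, so they are anchors. Moreover, by \eqref{eq:gamma}, in the expansion of $z$ in this basis the coefficient of $y_p$ for $p\in J$ is $z_J\gamma^J_p/(y_p)_J$.

Define $A_u\in\cA_\Gamma$ by
\[
A_uy_0=0,\qquad (A_uy_p)_J=(y_p)_J\sum_{q\in J\setminus p}u_{pq}.
\]
The vector $A_uy_p$ is the image of $y_p$ under a diagonal element of $\fa$, so $A_u\in\cK$. Applying row $J$ of $A_u$ to the expansion of $z$ gives the formula.
\end{proof}

We have $\Phi_J=0$ for $|J|\le1$, and $T_z$ projects isomorphically onto the coordinates with $|J|\le1$. Hence the map $u\mapsto A_uz\in V/T_z$ is identified with
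\[
\Phi=(\Phi_J)_{|J|\ge2}:\CC^{2\sigma_2}\longrightarrow\CC^{c}.
\]

Let $z'$ be defined by a second general vector $h'$. For an edge $J=\{p,q\}$, the solutions $\gamma^J$ for $h$ and for $h'$ are independent. So $A_uz\in T_z$ and $A_uz'\in T_{z'}$ force $u=0$. Since $\delta=2\sigma_2$, it follows that $u\mapsto A_u$ is an isomorphism onto $\cK/\fa$, and that
\begin{equation}\label{eq:twopoints}
\cK/\fa\longrightarrow V/T_z\oplus V/T_{z'}\quad\text{is injective.}
\end{equation}

\subsection{The system has maximal rank}

\begin{proposition}\label{prop:maxrank}
For general $M$ and $h$, the map $\Phi$ is injective or surjective.
\end{proposition}

The entries of $\Phi$ are rational functions of $(M,h)$, regular wherever all the systems \eqref{eq:gamma} are invertible. By semicontinuity we may specialize within this locus, and we take all $h_p=1$.

For an edge $J=\{p,q\}$, the vector $(\gamma^J_p,\gamma^J_q)$ is now proportional to $(1-M_{pq},1-M_{qp})$. The rows $\Phi_J$ indexed by edges are therefore independent, with common kernel
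\[
u_{pq}=(1-M_{qp})\theta_{pq},\qquad\theta_{qp}=-\theta_{pq}.
\]
On this kernel, the contribution of an edge $\{p,q\}$ to $\Phi_J$ is
\[
\theta_{pq}\big[(\gamma^J_p+M_{pq}\gamma^J_q)-(\gamma^J_q+M_{qp}\gamma^J_p)\big]
=-\theta_{pq}\sum_{s\in J\setminus\{p,q\}}(M_{ps}-M_{qs})\gamma^J_s
\]
by \eqref{eq:gamma}. So it suffices to prove maximal rank for
\begin{equation}\label{eq:Psi}
\Psi=(\Psi_J)_{|J|\ge3},\qquad
\Psi_J(\theta)=\sum_{\substack{p,q,s\in J\\ \text{distinct}}}\theta_{pq}\,M_{ps}\,\gamma^J_s ,
\end{equation}
where the sum is over ordered triples. The source of $\Psi$ has dimension $\sigma_2$ and the target has dimension $\sigma_3+\sigma_4+\cdots$.

\begin{lemma}\label{lem:three}
If $r=3$ and $\sum1/n_i\ge1$, then $\Psi$ is surjective for general $M$.
\end{lemma}

\begin{proof}
Order the parts so that $n_1\le n_2\le n_3$. Then $n_1\le2$, or all $n_i=3$. Let $x,p,q$ denote vertices in $P_1,P_2,P_3$ respectively.

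Take the off-diagonal entries of $M$ to be $\epsilon$ times those of a matrix $\beta$ with $\beta_{xp}=\beta_{xq}=0$. As $\epsilon\to0$, each $\gamma^J_s$ tends to $1$, and
\[
\epsilon^{-1}\Psi_{\{x,p,q\}}\longrightarrow\theta_{pq}(\beta_{px}-\beta_{qx})+\beta_{pq}\theta_{px}+\beta_{qp}\theta_{qx}.
\]
For $s\in P_2\cup P_3$, form the vectors $\nu_s=(\beta_{sx})_x$ and $\alpha_s=(\theta_{sx})_x$ in $\CC^{n_1}$, and take the $\nu_s$ general. The limit map is surjective if and only if
\begin{equation}\label{eq:bipartite}
(\alpha_s)_s\longmapsto(\beta_{pq}\alpha_p+\beta_{qp}\alpha_q)_{p,q}\in\bigoplus_{p,q}\CC^{n_1}/\langle\nu_p-\nu_q\rangle
\end{equation}
is surjective. If $n_1=1$, the target is zero.

Suppose $n_1=2$. A set of edges touching $a$ vertices of $P_2$ and $b$ vertices of $P_3$ has at most $ab\le2(a+b)$ elements, because $\frac1a+\frac1b\ge\frac1{n_2}+\frac1{n_3}\ge\frac12$. By Hall's theorem, we can assign each edge $pq$ to one of its ends so that no vertex receives more than two edges. Set $(\beta_{pq},\beta_{qp})=(1,0)$ if the edge is assigned to $p$, and $(0,1)$ otherwise. Then \eqref{eq:bipartite} is a direct sum of maps from $\CC^2$ to its quotients by at most two distinct lines. So it is surjective.

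Suppose all $n_i=3$. Label the vertices $p_i,q_i$ with $i\in\mathbb Z/3$. Set $(\beta_{pq},\beta_{qp})$ equal to $(1,1)$ on the edges $p_iq_i$, to $(1,0)$ on $p_iq_{i+1}$, and to $(0,1)$ on $p_{i+1}q_i$. An element of the kernel of \eqref{eq:bipartite} satisfies
\[
\alpha_{p_i}\in\langle\nu_{p_i}-\nu_{q_{i+1}}\rangle,\qquad
\alpha_{q_i}\in\langle\nu_{p_{i+1}}-\nu_{q_i}\rangle,\qquad
\alpha_{p_i}+\alpha_{q_i}\in\langle\nu_{p_i}-\nu_{q_i}\rangle .
\]
These three lines in $\CC^3$ are independent, so the kernel is zero. The source and target both have dimension $18$.
\end{proof}

\begin{lemma}\label{lem:four}
For $G=K_{1,1,1,2}$, the map $\Psi$ is bijective for general $M$.
\end{lemma}

\begin{proof}
Here $\Psi$ is a $9\times9$ system. Call the three singleton vertices $1,2,3$, and call the other two $4,5$. For $x\in\{4,5\}$ and $p\in\{1,2,3\}$, put $M_{xp}=1$. Put $M_{13}=M_{14}=M_{25}=\epsilon$, and let all other off-diagonal entries be zero.

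Substitute $\theta_{xp}=\epsilon\alpha_{xp}$, divide each $\Psi_J$ by $\epsilon$, and let $\epsilon\to0$. In the limit, $\gamma^J_p=1$ for $p\le3$, and $\gamma^J_x=2-|J|$. Write $a_{px}=M_{px}/\epsilon$ and
\[
S_x=\sum_{p<q\le3}(a_{px}-a_{qx})\theta_{pq},
\]
so that $S_4=\theta_{12}+\theta_{13}$ and $S_5=\theta_{23}-\theta_{12}$. The limits of the rows are
\begin{align*}
J=\{1,2,3\}&:\quad\theta_{12},\\
J=\{p,q,x\}&:\quad\alpha_{xp}+\alpha_{xq}-(a_{px}-a_{qx})\theta_{pq},\\
J=\{1,2,3,x\}&:\quad\theta_{12}+2(\alpha_{x1}+\alpha_{x2}+\alpha_{x3})-2S_x .
\end{align*}
The row $\{1,2,3,x\}$ minus the rows of its four triangles equals $-S_x$. So on the kernel $\theta_{12}=S_4=S_5=0$, which gives $\theta_{13}=\theta_{23}=0$. Then $\alpha_{xp}+\alpha_{xq}=0$ for all three pairs $p,q$, and so $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:maxrank}]
The row $\Psi_J$ involves only the values of $\theta$ and $M$ on edges of $J$. So the system of a subgraph of $G$, not necessarily induced, is a subsystem of that of $G$. In particular, $\Psi$ is injective for general $M$ if each edge of $G$ lies in a subgraph whose system is injective.

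If $r=2$, the target of $\Psi$ is zero. If $r=3$ and $\sum1/n_i\ge1$, use Lemma \ref{lem:three}. For $K_{3,3,3}$, $K_{2,4,4}$ and $K_{2,3,6}$ we have $\sigma_2=\sigma_3$, so their systems are bijective. If $r=3$ and $\sum1/n_i<1$, each edge lies in a copy of one of these three graphs, and $\Psi$ is injective.

For $K_{1,1,1,1}$, the rows are among those of Lemma \ref{lem:four}, so $\Psi$ is surjective. In all other cases with $r\ge4$, each edge lies in a copy of $K_{1,1,1,2}$, and $\Psi$ is injective.
\end{proof}

Propositions \ref{prop:goal} and \ref{prop:maxrank}, together with \eqref{eq:twopoints}, show that every Segre variety satisfies interpolation.

It remains to evaluate $\lfloor\delta/c\rfloor$, where $c=\sigma_2+\sigma_3+\cdots$. It equals $2$ for $r=2$. For $r\ge3$ it equals $1$ if $\sigma_2\ge\sigma_3+\sigma_4+\cdots$, and $0$ otherwise. For $r=3$ this inequality reads $\sum1/n_i\ge1$. For $r=4$, the function $\sigma_3+\sigma_4-\sigma_2$ is strictly increasing in each $n_i$ and vanishes at $(1,1,1,2)$. For $r\ge5$ the inequality fails, since $3\sigma_3\ge(r-2)\sigma_2$ and $\sigma_4>0$. This proves Theorem \ref{thm:SV} when all $d_i=1$.

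\section{Adding Veronese factors}\label{sec:mixed}

Now suppose $d_1\ge2$. Let $\sigma'_k$ be the elementary symmetric polynomials in $n_2,\dots,n_r$. Then $v\ge(1+2n_1)(1+\sigma'_1+\sigma'_2)$, so
\[
c>2n_1\sigma'_1+2\sigma'_2=\delta .
\]
To finish the proof of Theorem \ref{thm:SV}, we verify Proposition \ref{prop:goal}(1). We begin with a fact about a single factor.

\begin{lemma}\label{lem:diagonal}
Take a general basis of points and two general points $y^d,z^d$ on a Veronese variety of degree $d\ge2$. If a diagonal operator $D$ satisfies $Dy^d\in T_{y^d}$ and $Dz^d\in T_{z^d}$, then $D$ is a scalar.
\end{lemma}

\begin{proof}
By semicontinuity it suffices to treat one basis. Suppose first that $n=1$, and let $\xi_0,\dots,\xi_d$ be affine coordinates of the basis points. The eigenvalues of $D$, as a function of $\xi_a$, lie in the span of $1$ and $1/(y-\xi_a)$, and also in the span of $1$ and $1/(z-\xi_a)$. These three functions are independent on $d+1\ge3$ points, so $D$ is a scalar.

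For $n\ge2$ we use the basis $\Delta$ and normalize $|y|=|z|=d$. There are $u,u'\in E$ such that the eigenvalue of $D$ on $a^d$ is
\[
\partial_u\log L_a(y)=\partial_{u'}\log L_a(z).
\]
Subtracting multiples of $y$ from $u$ and of $z$ from $u'$ changes each side by a constant, so we may assume $|u|=|u'|=0$ and that the two sides differ by a constant. By \eqref{eq:lagrange}, the sum $\sum_j\sum_{k<a_j}\kappa_{jk}$ is then independent of $a\in\Delta$, where
\[
\kappa_{jk}=\frac{u_j}{y_j-k}-\frac{u'_j}{z_j-k}.
\]
Let $j,j',j''$ be distinct. Compare $a=b+e_j$ with $a=b+e_{j'}$, first for $b=(d-1)e_{j''}$ and then for $b=e_j+(d-2)e_{j''}$. This shows that all $\kappa_{j0}$ and $\kappa_{j1}$ have a common value $\kappa$. Hence
\[
\kappa=z_j\kappa_{j0}-(z_j-1)\kappa_{j1}=u_j\,\frac{y_j-z_j}{y_j(y_j-1)} .
\]
For general $y,z$ we have $\sum_jy_j(y_j-1)/(y_j-z_j)\neq0$, since this function has a pole along $y_0=z_0$. So $|u|=0$ gives $\kappa=0$. Thus $u=0$ and $D$ is a scalar.
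\end{proof}

\subsection{The product configuration}

Let $X_i\subset\PP V_i$ be the factors of $X$, and keep the index sets $P_i$. Choose an anchored basis of each $X_i$, with anchors $g_i$ and $f_p$ for $p\in P_i$.
\begin{itemize}
\item If $d_i\ge2$, take it to be general.
\item If $d_i=1$, take the basis $o_i,e_p$, with $g_i=o_i+\sum e_p$ and $f_p=e_p$.
\end{itemize}
Proposition \ref{prop:product} gives an anchored basis $\Gamma$ of $X$. Its anchors are $y_0=g_1\otimes\dots\otimes g_r$ and the points $y_p$ obtained from $y_0$ by replacing $g_i$ with $f_p$, for $p\in P_i$. Let $z=z_1\otimes\dots\otimes z_r$ be a general point of $X$.

For $p\in P_i$ we define two operators on $V_i$, and let them act on $V$ through the $i$-th factor.
\begin{itemize}
\item $A_p$ is the element of the image of $\mathfrak{gl}_{n_i+1}$ which fixes $f_p$ and kills the other anchors of $X_i$.
\item The $D_p$ are diagonal operators such that the $D_pg_i$ form a basis of $T_{g_i}/\langle g_i\rangle$. If $d_i=1$, we take $D_p$ to be the projection onto $e_p$.
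\end{itemize}
The $A_pz_i$ lie in $T_{z_i}$ and are independent modulo $z_i$. The $D_pz_i$ are also independent modulo $z_i$. If $d_i\ge2$, they are independent modulo $T_{z_i}$ by Lemma \ref{lem:diagonal}.

For $p,q$ in different parts, $A_pD_q$ lies in $\cA_\Gamma$. It sends $y_p$ to $D_qy_p\in T_{y_p}$ and kills the other anchors. So
\[
B(u)=\sum u_{pq}A_pD_q\in\cK\qquad\text{for all }u\in\CC^{2\sigma_2}.
\]
For $S\subset\{1,\dots,r\}$, let $\pi_S:V\to\bigotimes_{i\in S}V_i/\langle z_i\rangle$ be the tensor product of the quotient maps for $i\in S$ with fixed linear forms taking the value $1$ on $z_k$ for $k\notin S$. Then $\pi_S(T_z)=0$ for $|S|\ge2$, and $\pi_S(B(u)z)=0$ for $|S|\ge3$.

Suppose $B(u)z\in T_z$. Applying $\pi_{\{i,j\}}$ gives
\[
\sum_{p\in P_i,\,q\in P_j}\big(u_{pq}\,A_pz_i\otimes D_qz_j+u_{qp}\,D_pz_i\otimes A_qz_j\big)=0 .
\]
If $d_j\ge2$, reducing the second factor modulo $T_{z_j}$ shows that all these $u_{pq}$ vanish, and then so do the $u_{qp}$. Thus $u$ is supported on pairs of vertices from factors of degree $1$. Call such pairs \emph{linear}.

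If $d_i=1$, write $z_i=o_i+\sum\zeta_pe_p$. Then $A_pz_i=(\zeta_p-1)e_p$ and $D_pz_i=\zeta_pe_p$. So each linear pair satisfies
\begin{equation}\label{eq:first}
(1-\zeta_p^{-1})\,u_{pq}+(1-\zeta_q^{-1})\,u_{qp}=0 .
\end{equation}

\subsection{Moving one anchor}

We obtain a second equation for each linear pair by deforming the configuration. Fix $s\in P_1$ and general numbers $\mu_p$. In the anchor $y_s$, replace each factor $g_i$ with $d_i=1$ by $g_i+\epsilon\sum_{p\in P_i}\mu_pe_p$, and call the result $y_s(\epsilon)$. For small $\epsilon$ we still have an anchored basis, and the corresponding spaces $\cK_\epsilon$ form a vector bundle.

For $u$ supported on linear pairs, set
\[
B_\epsilon(u)=B(u)-\sum u_{pq}\,\frac{\epsilon\mu_p}{1+\epsilon\mu_p}\,A_sD_pD_q .
\]
The correction lies in $\cA_\Gamma$ and kills every anchor other than $y_s(\epsilon)$. Moreover $B_\epsilon(u)$ kills $y_s(\epsilon)$, because $A_p$ and $\frac{\epsilon\mu_p}{1+\epsilon\mu_p}D_p$ agree on $g_i+\epsilon\sum\mu_{p'}e_{p'}$. Hence $B_\epsilon(u)\in\cK_\epsilon$. Extend this formula to a holomorphic family of linear maps $B_\epsilon:\CC^{2\sigma_2}\to\cK_\epsilon$ with $B_0=B$, and put
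\[
R_\epsilon(u)=B_\epsilon(u)z\in V/T_z .
\]

Let $R'_0$ be the derivative at $\epsilon=0$. Suppose that $u\in\ker R_0$ and that $R'_0(u)$ lies in the image of $R_0$. For factors $i,j$ of degree $1$, the map $\pi_{\{1,i,j\}}$ kills that image, so
\[
0=A_sz_1\otimes\sum_{p\in P_i,\,q\in P_j}(\mu_pu_{pq}+\mu_qu_{qp})\,\zeta_p\zeta_q\,e_p\otimes e_q .
\]
Thus $\mu_pu_{pq}+\mu_qu_{qp}=0$ for every linear pair. For general $\mu$, this and \eqref{eq:first} force $u=0$.

So $R'_0$ induces an injection from the kernel of $R_0$ to its cokernel. It follows that $R_\epsilon$ is injective for small $\epsilon\ne0$. Now $R_\epsilon$ factors through $\cK_\epsilon/\fa$, which has dimension $2\sigma_2$. Therefore $\cK_\epsilon/\fa\to V/T_z$ is injective. This completes the proof of Theorem \ref{thm:SV}. \qed

\section{Grassmannians and other flag varieties}\label{sec:flag}

\begin{proof}[Proof of Theorem \ref{thm:Gr}]
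The lower bound was proved in Section \ref{sec:anchors}. By \eqref{eq:upper}, it remains to determine when $\delta<c$. For $\Gr(a,a+b)$ we have
\[
\delta=(ab+1)^2-(a+b)^2=(a^2-1)(b^2-1),\qquad c=\sum_{j\ge2}\binom aj\binom bj .
\]
For $j\ge2$ the ratio $\binom bj/(b^2-1)$ is nondecreasing in $b\geq2$, so $c/\delta$ is nondecreasing in both $a$ and $b$. The following values therefore give $\delta<c$ outside the listed cases.
\[
\begin{array}{c|ccccc}
(a,b)&(3,43)&(4,14)&(5,9)&(6,8)&(7,7)\\ \hline
\delta&14784&2925&1920&2205&2304\\
c&15050&3003&1956&2954&3382
\end{array}
\]
\end{proof}

For other flag varieties we use a bound that holds for every $X$. The \emph{generic rank} of $X$ is the least $g$ such that the $g$-th secant variety of $X$ is all of $\PP V$.

\begin{proposition}\label{prop:rank}
If $X$ has generic rank $g$, then $m(X)\ge v+\lfloor v/g\rfloor-1$.
\end{proposition}

\begin{proof}
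Put $w=\lfloor v/g\rfloor-1$, and let $x_1,\dots,x_g$ be general points of $X$. They are linearly independent, and $\sum T_{x_j}=V$ by Terracini's lemma. In $V/\langle x_1,\dots,x_g\rangle$, the dimension of the span of $k$ of the $T_{x_j}$ is a concave function of $k$. Its value at $g$ is $v-g\ge gw$, so its value at $k$ is at least $kw$.

Rado's theorem \cite{Rad42} says that one can choose independent vectors, one from each member of a finite family of subspaces, provided that any $k$ members span a space of dimension at least $k$. Apply it with each $T_{x_j}$ repeated $w$ times. We get $u_{j1},\dots,u_{jw}\in T_{x_j}$ such that the $x_j$ and the $u_{jk}$ together are independent. Complete them to a basis of $V$ using points of $X$, and let $\ell_{jk}$ be the coordinate dual to $u_{jk}$.

Replace each $u_{jk}$ by a point $x_{jk}(\epsilon)=x_j+\epsilon u_{jk}+O(\epsilon^2)$ of $X$. For small $\epsilon\ne0$ this gives a basis $\Gamma_\epsilon$ of points of $X$. The coordinate dual to $x_{jk}(\epsilon)$, multiplied by $\epsilon$, tends to $\ell_{jk}$. So $\cA_{\Gamma_\epsilon}$ has subspaces converging to the $\ell_{jk}\otimes T_{x_j}$.

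For general points $y_1,\dots,y_w$ of $X$, each matrix $(\ell_{jk}(y_l))_{k,l}$ is invertible. Evaluation at these points therefore maps $\sum_{j,k}\ell_{jk}\otimes T_{x_j}$ onto $\sum_jT_{x_j}^{\,w}=V^w$. Hence $\cA_{\Gamma_\epsilon}\to V^w$ is surjective for small $\epsilon\neq0$, and Lemma \ref{lem:criterion} applies to $\Gamma_\epsilon\cup\{y_1,\dots,y_w\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GP}]
Blomenhofer and Casarotti proved that an invariant irreducible cone of dimension $t$ in an irreducible representation of dimension $v$ has generic rank $g\le v/t+t$ \cite[Theorem 1.1]{BC23}. This applies to $X$, since $V$ is irreducible by the Borel--Weil theorem. As $v\ge t^3$, we get
\[
g(t-1)\le v-v/t+t(t-1)\le v .
\]
Proposition \ref{prop:rank} now gives $m(X)\ge v+t-2=N+n$. The upper bound follows from \eqref{eq:upper}, because $\delta<t^2<c$.
\end{proof}

\section{Concluding remarks and questions}\label{sec:end}

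Theorem \ref{thm:SV} settles the interpolation problem for products of projective spaces. Our results for other homogeneous varieties are less complete. For Grassmannians we have not treated the extra linear space of Definition \ref{def:interp}. In the $56$ cases of Theorem \ref{thm:Gr}, and for Grassmannians of lines, the parameter count allows more points than we obtain.

\begin{question}
Do all Grassmannians satisfy interpolation? In particular, does $\Gr(2,k)$ pass through $N+n+8$ general points for $k\ge9$?
\end{question}

By Proposition \ref{prop:goal}, this would follow from an analogue of the linear system of Section \ref{sec:segre} having maximal rank. For other flag varieties, the proof of Proposition \ref{prop:minuscule} breaks down as soon as $V$ has weights that are not extremal.

\begin{question}
Does every rational homogeneous variety, in every complete embedding, have an anchored basis?
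\end{question}

A positive answer would close the gap of two points in Theorem \ref{thm:GP}.

\end{document}
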